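\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Lo}{\mathbf{L}^1}
\newcommand{\Li}{\mathbf{L}^\infty}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\title{A Glimm--Lax theorem and quantitative compactness estimates\\
for $n\times n$ systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend the Glimm--Lax theorem from two conservation laws to an open set of systems of any size. Let $u_t+F(u)_x=0$ be strictly hyperbolic and genuinely nonlinear at the origin, and suppose that the coefficients coupling three distinct wave families are small. Then every datum of small $\Li$ norm $M$ generates a global entropy weak solution. Its amplitude stays of order $M$, and its variation at time $t$ on an interval $J$ is at most of order $|J|/t+M$. Neither Riemann coordinates nor any regularity of the data is required. We deduce that the states reached from bounded, compactly supported data have Kolmogorov $\varepsilon$-entropy in $\Lo$ at most of order $1/\varepsilon$, which is sharp when there is a strictly convex entropy. For these systems, this answers the question of P.D.~Lax on the compactness created by the flow.
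\end{abstract}

\section{Introduction}

Consider the Cauchy problem for a system of $n$ conservation laws
\begin{equation}\label{CL}
u_t+F(u)_x=0,\qquad u(0,\cdot)=u_0,\qquad t\ge0,\quad x\in\R,
\end{equation}
where $F$ is smooth on a convex open neighborhood of $0\in\R^n$ and $F(0)=0$. Setting $u=v_x$, one can also read \eqref{CL} as a system of Hamilton--Jacobi equations $v_t+F(v_x)=0$. We call a bounded weak solution of \eqref{CL} an \emph{entropy weak solution} if
\[
\iint\big(\eta(u)\varphi_t+q(u)\varphi_x\big)\,dx\,dt+\int\eta(u_0)\varphi(0,\cdot)\,dx\ge0
\]
for every test function $\varphi\ge0$ and every $C^2$ entropy pair $(\eta,q)$ with $\eta$ convex.

A single equation with uniformly convex flux turns bounded data instantly into functions of locally bounded variation. Lax~\cite{Lax78,Lax02} proposed to measure this loss of information, and with it the resolution needed by a numerical scheme, through the following notion of Kolmogorov.

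\begin{definition}
For a subset $K$ of a metric space $X$, the $\varepsilon$-entropy $\mathcal H_\varepsilon(K\,|\,X)$ is the binary logarithm of the least number of sets of diameter at most $2\varepsilon$ that cover $K$.
\end{definition}

The entropy has order $1/\varepsilon$ for convex scalar laws~\cite{DLG,AGN1}. Ancona, Cannarsa and Nguyen~\cite{ACN} found the order $1/\varepsilon^N$ for uniformly convex Hamilton--Jacobi equations in $\R^N$. For general systems, the estimates of Ancona, Glass and Nguyen~\cite{AGN2} concern data of small total variation, which are compact to begin with. For merely bounded data they cover Temple systems.

The real issue for systems is whether the flow \emph{creates} compactness. For $n=2$ it does, by the theorem of Glimm and Lax~\cite{GL}. For $n\ge3$, even the existence of a solution with small bounded data has been known, as far as we are aware, only under special structural conditions such as the existence of Riemann coordinates. The aim of this paper is to treat an open set of systems, for every $n$.

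We make the following \textbf{Standing Assumptions}.
\begin{itemize}
\item[\bf(H1)] $DF(0)$ has real, distinct eigenvalues $\lambda_1^0<\dots<\lambda_n^0$.
\item[\bf(H2)] Every field is genuinely nonlinear at the origin: $\nabla\lambda_i(0)\cdot r_i(0)\ne0$, where $\lambda_i(u)$ and $r_i(u)$ are the eigenvalues and right eigenvectors of $DF(u)$.
\end{itemize}
We take as basis of $\R^n$ the vectors $r_i(0)$, normalized by $\nabla\lambda_i(0)\cdot r_i(0)=1$. Then $DF(0)$ is diagonal, and the numbers
\[
c_{ijk}:=\partial_j\partial_kF_i(0)
\]
satisfy $c_{iii}=1$. When $i,j,k$ are distinct, $c_{ijk}$ measures the $i$-wave produced by the crossing of a $j$-wave and a $k$-wave. These are the coefficients of three-wave resonance~\cite{MR}. Our last assumption involves constants $\Lambda\ge1$ and $\kappa>0$.
\begin{itemize}
\item[\bf(H3)] One has $|\lambda_i^0|\le\Lambda$, $\lambda^0_{i+1}-\lambda^0_i\ge1/\Lambda$ and $|c_{ijk}|\le\Lambda$ for all indices, and
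\[
|c_{ijk}|\le\kappa\qquad\text{whenever $i,j,k$ are pairwise distinct.}
\]
\end{itemize}

\begin{theorem}\label{main}
For every $n$ and $\Lambda$ there are $\kappa>0$ and $C_0$ with the following property. If $F$ satisfies {\bf(H1)--(H3)}, there is $M_0\in(0,1]$ such that, whenever $M:=\|u_0\|_{\Li}\le M_0$, problem \eqref{CL} has an entropy weak solution $u\in C((0,\infty);\Lo_{loc})$ satisfying
\begin{equation}\label{est}
\|u(t)\|_{\Li}\le C_0M,\qquad \TV(u(t);J)\le C_0\Big(\frac{|J|}{t}+M\Big)
\end{equation}
for all $t>0$ and all bounded intervals $J$. Moreover:
\begin{itemize}
\item[(i)] if $u_0$ vanishes outside $[-L,L]$, then $u(t,x)=0$ for $|x|>L+(\Lambda+1)t$;
\item[(ii)] if $u_0$ has period $P$ and mean $\bar m$, then $u(t)$ has period $P$ and $\|u(t)-\bar m\|_{\Li}\le C_0P/t$.
\end{itemize}
\end{theorem}

For each such datum choose any solution with these properties, and call $S_tu_0$ its value at time $t$. Set
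\[
\mathcal C_{[L,M]}:=\big\{u_0\in\Li(\R,\R^n)\ \big|\ \mathrm{supp}(u_0)\subset[-L,L],\ \|u_0\|_{\Li}\le M\big\}.
\]

\begin{theorem}\label{entropy}
In the setting of Theorem~\ref{main}, let $L,T>0$ and $0<M\le M_0$. The following hold for all sufficiently small $\varepsilon>0$.
\begin{itemize}
\item[(i)] With a constant $C$ depending only on $n$ and $\Lambda$,
\[
\mathcal H_\varepsilon\big(S_T(\mathcal C_{[L,M]})\,\big|\,\Lo(\R)\big)\le C\,\frac{(L+T)^2}{T}\cdot\frac1\varepsilon .
\]
\item[(ii)] If the system has an entropy with positive definite Hessian, then
\[
\mathcal H_\varepsilon\big(S_T(\mathcal C_{[L,M]})\,\big|\,\Lo(\R)\big)\ge \frac{L^2}{512\,T}\cdot\frac1\varepsilon .
\]
\end{itemize}
\end{theorem}

For $n\le2$ the condition involving $\kappa$ is empty, and we recover the existence and decay theorem of~\cite{GL}, reproved in~\cite{BCM}. For $n\ge3$, the existence of Riemann coordinates forces $c_{ijk}=0$ for distinct indices. Thus Theorem~\ref{main} covers every genuinely nonlinear, strictly hyperbolic system with Riemann coordinates, Temple systems~\cite{BG} included, and \emph{all smooth fluxes that are $C^2$-close to it} at the origin. An example is the system of plane elastic waves $y_{tt}=(\nabla W(y_x))_x$, $y\in\R^d$, with
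\[
W(p)=\sum_{i=1}^d\Big(\frac{\mu_i^2p_i^2}{2}+\frac{p_i^3}{6}\Big)+\beta\,W_1(p),\qquad 0<\mu_1<\dots<\mu_d .
\]
Here $W_1=O(|p|^3)$ is an arbitrary smooth coupling and $|\beta|$ is small. For all these systems, Glimm's theorem~\cite{G} holds with no condition at all on the variation of the data.

Some restriction on resonance is to be expected. Resonant interactions can amplify the variation~\cite{JMR}. They can also prevent decay, in asymptotic and model equations~\cite{P,Y2} and in gas dynamics~\cite{TY2}. We do not determine the best $\kappa$, and we do not treat linearly degenerate fields. Nor do we claim uniqueness for bounded data; see~\cite{CFK} for recent work on that question when $n=2$.

The closest earlier work for $n\ge3$ is that of Cheverry. He played genuine nonlinearity against weak quadratic interactions, first for the equations of nonlinear geometric optics~\cite{Ch1}, then for solutions of small amplitude whose initial variation is controlled on intervals of a fixed length~\cite{Ch2}. Sup-norm and large-variation estimates for BV data are due to Young~\cite{Y1} and to Temple and Young~\cite{TY1}, who exploit coordinates adapted to the interactions. We use both ideas.

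Bounded data raise a further difficulty. They contain infinitely many scales, and resonance may multiply the amplitude by $1+O(\kappa)$ at each of them. To overcome this, we cut time into windows whose lengths $T$ grow geometrically. With $\delta$ a fixed multiple of $M$, we argue on each window in three steps.
\begin{itemize}
\item[1.] A variation of order $\delta$ on intervals of length $\delta T$ remains of that order throughout the window.
\item[2.] At the end of the window this variation has dropped to a universal multiple of $\delta$. This is the spreading of rarefactions of~\cite{GL,BC}, measured with a weight that cancels the effect of the other families.
\item[3.] The final amplitude is controlled by the \emph{integrals} of the solution over short intervals at the start of the window. We compare the action of a backward characteristic with that of a competing curve, as in the Hopf--Lax formula. In these integrals the errors from earlier windows form a geometric series, so the amplitude does not accumulate. (For $n=2$, integral estimates are also used to bound the amplitude in~\cite{BCM}.)
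\end{itemize}

Section~\ref{sec2} sets up the coordinates, the approximate solutions and their characteristics. Section~\ref{sec3} carries out the three steps and proves Theorem~\ref{main} and Theorem~\ref{entropy}-(i). Section~\ref{sec4} contains the lower estimate.

\section{Notation and preliminaries}\label{sec2}

We use the following conventions.
\begin{itemize}
\item $|v|=\max_i|v_i|$ on $\R^n$, and $e_1,\dots,e_n$ is the canonical basis.
\item $|J|$ is the length of an interval $J$. We write $\TV(v;J)$ for the sum of the variations on $J$ of the components of $v$, taken right-continuous.
\item Constants denoted by $C$, or implied in $O(\cdot)$, depend \emph{only on $n$ and $\Lambda$}. The number $\kappa$ is small in terms of $n$ and $\Lambda$.
\item The amplitude $\delta$ satisfies $0<\delta\le\delta_*$, where $\delta_*\le\kappa$ is small and may depend on $F$ and $\kappa$.
\end{itemize}
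For Riemann problems and front tracking we refer to~\cite[Chapters 5 and 7]{B}.

\subsection{Approximate Riemann coordinates}

Near the origin we use the coordinates
\begin{equation}\label{w}
w_i:=u_i-\sum_{k\ne i}\frac{\frac12c_{ikk}u_k^2+c_{iik}u_iu_k}{\lambda_k^0-\lambda_i^0},
\end{equation}
and we denote a state by either $u$ or $w$. Let $\sigma\mapsto\Psi_k(\sigma)w$ be the $k$-th Lax curve through $w$, parametrized by the increment $\sigma$ of $w_k$. Rarefactions have $\sigma>0$ and shocks have $\sigma<0$. Put
\[
a_i(w):=\lambda_i^0+\sum_{k\ne i}c_{iik}w_k,\qquad p_i(w):=\frac12\sum_{k\ne i}c_{ikk}w_k^2 .
\]

\begin{lemma}\label{coord}
If $\delta_*$ is small enough, the following hold for states and wave sizes of modulus at most $100\,\delta$.
\begin{itemize}
\item[(i)] $u=w+O(\delta^2)$, $\ \lambda_i=a_i+w_i+O(\kappa\delta)$, $\ \partial\lambda_i/\partial w_k=c_{iik}+O(\kappa)$, and
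\begin{equation}\label{flux}
F_i-\lambda_i^0u_i=\tfrac12w_i^2+(a_i-\lambda_i^0)w_i+p_i+O(\kappa\delta^2).
\end{equation}
\item[(ii)] $\Psi_k(\sigma)w=w+\sigma e_k+G_k(\sigma,w)$, with $|G_k|\le C\kappa\delta|\sigma|$ and $|D_wG_k|\le C\kappa|\sigma|$.
\item[(iii)] Let $w^+=\Psi_k(\sigma'')\Psi_j(\sigma')w^-$ with $j\ge k$. The waves solving the Riemann problem $(w^-,w^+)$ have sizes
\[
(\sigma_1,\dots,\sigma_n)=\sigma'e_j+\sigma''e_k+O(\kappa|\sigma'\sigma''|).
\]
Moreover, $w^+$ differs by $O(\kappa|\sigma'\sigma''|)$ from $\Psi_j(\sigma')\Psi_k(\sigma'')w^-$ if $j>k$, and from $\Psi_k(\sigma'+\sigma'')w^-$ if $j=k$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Taylor's formula together with {\bf(H3)}. The remainders, whose constants depend on $F$, are absorbed by taking $\delta_*$ small.

Normalize $r_k(u)$ so that its $k$-th component is $1$. For $i\ne k$, its $i$-th component is then $\sum_mc_{ikm}u_m/(\lambda_k^0-\lambda_i^0)$ up to quadratic terms. By \eqref{w},
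\[
\nabla w_i\cdot r_k=\sum_{m\ne i,k}\frac{c_{ikm}\,u_m}{\lambda_k^0-\lambda_i^0}+\text{quadratic terms}\qquad(i\ne k).
\]
Now write $r_k$ in the coordinates $w$, normalized by $\nabla w_k\cdot r_k=1$. We get $r_k(0)=e_k$ and $Dr_k(0)=O(\kappa)$. Shock and rarefaction curves have second order contact, so $G_k$ is of class $C^2$ and
\[
G_k(0,w)=0,\qquad \partial_\sigma G_k(0,w)=r_k-e_k,\qquad \partial^2_\sigma G_k(0,w)=(Dr_k)\,r_k .
\]
Thus $DG_k(0,0)=0$ and $D^2G_k(0,0)=O(\kappa)$. For small $\delta_*$ we obtain $|D^2G_k|\le C\kappa$ and $|DG_k|\le C\kappa\delta$, which gives (ii).

It follows that a composition of Lax curves differs from its linear part by a map with first derivatives $O(\kappa\delta)$ and second derivatives $O(\kappa)$. The same is true of the inverse map that solves the Riemann problem. Hence each error in (iii) is a function of $(\sigma',\sigma'')$ with second derivatives $O(\kappa)$. It vanishes on both axes, so it is $O(\kappa|\sigma'\sigma''|)$.
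\end{proof}

We fix $b=b(n,\Lambda)\ge1$ such that
\[
|\lambda_i(w)-\lambda_i^0|\le b\delta,\qquad |a_i(w)-\lambda_i^0|\le b\delta\qquad\text{for }|w|\le20\,\delta,
\]
and we assume $b\delta_*\le1/(10\Lambda)$. Set $\lambda^0_{n+1}:=\Lambda+1$. For $1\le k\le n+1$, a \emph{$k$-band} is a set
\[
\big\{(t,x)\ \big|\ 0\le t\le1,\ |x-y-\lambda_k^0t|\le(b+1)\delta\big\},\qquad y\in\R .
\]

\subsection{Front tracking approximations}

We use front tracking with a cutoff on generations, in the manner of~\cite{BJ}, and we weight fronts by generation as in~\cite{AC}. The variation of our data is not small, so all the required bounds will be proved. In the rest of this section we assume that all states satisfy $|w|\le20\,\delta$.

Fix an integer $N$ with $\nu:=2^{-N}\le\kappa\delta$, and a periodic, piecewise constant datum. The approximate solution is piecewise constant and periodic in $x$. Each front $\alpha$ has a position $x_\alpha(t)$, a family $k_\alpha\in\{1,\dots,n+1\}$, a size $\sigma_\alpha$ and a generation $g_\alpha$. We write $\Delta_\alpha$ for the jump across it.

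A front of family $k\le n$ joins $w^-$ to $w^+=\Psi_k(\sigma)w^-$ and is called \emph{physical}. A shock moves within $\nu|\sigma|$ of its Rankine--Hugoniot speed, so that $\lambda_k(w^+)<\dot x<\lambda_k(w^-)$. A rarefaction front moves with a speed $\lambda_k(w^-)<\dot x<\lambda_k(w^+)$. In particular, two rarefaction fronts of the same family never meet. A front of family $n+1$ is \emph{nonphysical}: it carries an arbitrary jump, has size $|w^+-w^-|$, and moves with speed $\Lambda+1$. As usual, the speeds are adjusted within these ranges so that only two fronts meet at any point. Fronts are created by the following rules.
\begin{itemize}
\item At $t=0$ each Riemann problem is solved, and rarefactions are split into fronts of size at most $\nu$. These fronts have generation $0$.
\item When two physical fronts of generations $g',g''<N$ meet, the Riemann problem is solved. The outgoing wave of an incoming family is a single front. It continues the incoming one and keeps its generation, or the smaller generation if two fronts merge. The other waves are new and have generation $1+\max\{g',g''\}$. New rarefactions are split into fronts of size at most $\nu$.
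\item When two physical fronts meet and one has generation $N$, they cross with unchanged sizes. If they are of the same family, they merge instead, with the sum of the sizes and the smaller generation. The remaining jump becomes a nonphysical front of generation $N+1$.
\item When a nonphysical front meets a physical one, the latter keeps its size and the former carries the remaining jump. Both keep their generations.
\end{itemize}
Two given fronts meet finitely often in bounded time, counting modulo the period. So finitely many fronts of generation at most $g$ create finitely many of generation $g+1$. By induction on $g\le N$, the number of fronts and interactions per period is finite.

The \emph{weight} of a front is $s_\alpha:=2^{g_\alpha}|\sigma_\alpha|$. Nonphysical fronts have $|\sigma_\alpha|\le\nu s_\alpha$, so Lemma~\ref{coord}-(ii) gives
\begin{equation}\label{jump}
|\Delta_\alpha w_i|\le C\kappa\delta\,s_\alpha\qquad\text{whenever }k_\alpha\ne i.
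\end{equation}
Consider an interaction of fronts with sizes $\sigma',\sigma''$ and weights $s',s''$. By Lemma~\ref{coord}-(ii),(iii), for each family
\begin{equation}\label{inter}
\text{total outgoing weight}\ \le\ \text{total incoming weight}+C\kappa\,s's''.
\end{equation}
For each physical family, the sum of the signed sizes changes by $O(\kappa|\sigma'\sigma''|)$.

Let $\zeta,\gamma$ be Lipschitz curves, on each of which one of the two traces of the solution is selected. This selection tells on which side of the curve each front lies. For any functions $f,h$ of the state and for a.e.\ $t$,
\begin{equation}\label{green}
\frac{d}{dt}\int_{\zeta(t)}^{\gamma(t)}f\,dx=(f\dot\gamma-h)\big|_\gamma-(f\dot\zeta-h)\big|_\zeta\pm\sum_{\alpha}\big(\Delta_\alpha h-\dot x_\alpha\Delta_\alpha f\big).
\end{equation}
The sum runs over the fronts between the curves, and the sign is $+$ when $\zeta$ is on the left.

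\subsection{Backward characteristics}

Fix $i\le n$ and a point lying on no front. The \emph{$i$-path} from this point is the polygonal curve $\gamma$, with a selected trace, that is drawn backward to $t=0$ as follows.
\begin{itemize}
\item In a region where $w$ is constant it has speed $\lambda_i(w)$. It crosses the fronts of the other families.
\item Away from interaction points it cannot reach an $i$-shock. If it reaches an $i$-rarefaction front, it runs along that front and stays on the same side.
\item From an interaction point it continues to the right of the incoming fronts of families $>i$, and to the left of those of families $<i$. If there are incoming $i$-fronts, there is at most one outgoing $i$-front. The path then lies on the same side of all the incoming $i$-fronts as of the outgoing one, and on their left if there is no outgoing one.
\end{itemize}
These rules preserve the order of paths, although two paths may merge. We say that a front of a family other than $i$ is \emph{met} by $\gamma$ if it crosses $\gamma$, or if it is incoming or outgoing at an interaction point on $\gamma$. Each such occurrence is counted separately.

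\begin{lemma}\label{path}
\begin{itemize}
\item[(i)] The variation of $w_i$ along an $i$-path is at most $C\kappa\delta$ times the total weight of the fronts that it meets.
\item[(ii)] Let $\gamma_1^-,\gamma_1^+,\dots,\gamma_H^-,\gamma_H^+$ be $i$-paths ordered from left to right. Let $m_h(t)$ be the sum of the signed sizes of the $i$-fronts between $\gamma_h^-$ and $\gamma_h^+$. The $m_h$ change only at interactions, and each interaction contributes at most $C\kappa s's''$ to $\sum_h|m_h(t+)-m_h(t-)|$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) At a crossing, use \eqref{jump}. At an interaction point with an incoming $i$-front, join the two states of the path by going around the point on the side where the path lies. Only fronts of other families are crossed, so \eqref{jump} applies again. If there is no incoming $i$-front, one may also have to cross outgoing $i$-fronts. Their total size is $O(\kappa|\sigma'\sigma''|)=O(\kappa\delta s')$, and both incoming fronts are met.

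(ii) No $i$-front crosses a path. At an interaction with an incoming $i$-front, all the $i$-fronts involved lie on the same side of every path. So at most one $m_h$ changes, and it changes by $O(\kappa s's'')$. At any other interaction, the outgoing $i$-fronts have total size $O(\kappa s's'')$.
\end{proof}

\section{Upper estimates}\label{sec3}

\subsection{A-priori bounds on the approximate solutions}

We first work on the time window $[0,1]$. We consider periodic data $\bar w$ such that, for some $V\ge1$,
\begin{equation}\label{data}
\|\bar w\|_{\Li}\le\delta,\qquad \TV(\bar w;J)\le V\delta\quad\text{whenever }|J|\le\delta .
\end{equation}

\begin{proposition}\label{apriori}
There is $c_*=c_*(n,\Lambda)>0$ with the following property. If $\kappa V^2\le c_*$ and $\bar w$ is piecewise constant and satisfies \eqref{data}, then the approximate solution is defined on $[0,1]$, and:
\begin{itemize}
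\item[(i)] $|w|\le2\delta$;
\item[(ii)] at every time, the fronts in any interval of length $\delta$ have total weight at most $CV\delta$;
\item[(iii)] the sum of $s's''$ over the interactions in any band is at most $CV^2\delta$;
\item[(iv)] $w_i$ varies by at most $C\kappa V\delta$ along any $i$-path;
\item[(v)] all rarefaction fronts have size at most $2\nu$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $W:=C_*V\delta$, with $C_*=C_*(n,\Lambda)$ to be chosen. The constants $C$ in Steps 1 and 2 do not depend on $C_*$. Let $t_*\le1$ be the largest time such that, on $(0,t_*)$, one has $|w|\le2\delta$ and every interval of length $\delta$ carries weight at most $W$.

By Lemma~\ref{coord}-(ii), the initial Riemann fans contain only states with $|w|\le\delta+C\kappa\delta^2$, and their weight is at most $C$ times the jump of $\bar w$. So $t_*>0$ if $C_*$ is large. Interactions at time $t_*$ produce states with $|w|\le20\,\delta$. If $t_*<1$, choose $t'>t_*$ so that no interaction occurs in $(t_*,t']$. If $t_*=1$, put $t'=1$. We prove the estimates up to time $t'$, including the two bounds that define $t_*$. This forces $t_*=1$.

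\medskip\noindent{\bf 1.} \emph{Interactions.} Consider a trapezoid of height $\delta$ and base $C\delta$, whose sides move inward with speed $\Lambda+2$. No front enters it. Let
\[
Q(t):=\sum s_\alpha s_\beta ,
\]
where the sum runs over the pairs of fronts in the trapezoid with $x_\alpha<x_\beta$ and $k_\alpha\ge k_\beta$. Before each interaction the weight in the trapezoid is at most $CW$, so $Q\le CW^2$.

At an interaction the incoming pair leaves the sum. By \eqref{inter}, the outgoing weights exceed the incoming ones, family by family, by at most $E:=C\kappa s's''$ in total. Pairs of outgoing fronts are counted only when they are pieces of one new rarefaction. Hence
\[
Q(t+)-Q(t-)\le-s's''+CWE+E^2\le-\tfrac12s's'',
\]
provided $\kappa W$ is small, which holds if $c_*$ is small. The sum of $s's''$ over the trapezoid is therefore at most $CW^2$. Up to time $t'$, a band is covered by at most $2/\delta$ such trapezoids, so
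\begin{equation}\label{band}
\sum_{\text{band}}s's''\le CW^2/\delta .
\end{equation}

\noindent{\bf 2.} \emph{Weights.} Fix $t\le t'$, an interval $J$ of length $\delta$, and a family $k\le n+1$. The region
\[
\big\{(\tau,x)\ \big|\ 0\le\tau\le t,\ \ \mathrm{dist}\big(x+\lambda_k^0(t-\tau),J\big)\le b\delta(t-\tau)\big\}
\]
lies in a $k$-band. No $k$-front can enter it, because $k$-fronts have speed within $b\delta$ of $\lambda_k^0$. By \eqref{inter}, the weight of the $k$-fronts in $J$ at time $t$ is at most the initial weight on the base of the region, plus $C\kappa\sum s's''$. We sum over $k$ and use \eqref{data} and \eqref{band}. The weight in $J$ is at most
\[
C_1V\delta+C_1\kappa W^2/\delta=C_1V\delta\,(1+\kappa C_*^2V),
\]
where $C_1$ does not depend on $C_*$. Choose $C_*\ge2C_1$, and then $c_*\le C_*^{-2}$. The weight is then at most $W$. This proves (ii) and (iii).

\medskip\noindent{\bf 3.} \emph{Crossings.} Let $\gamma$ be an $i$-path, or a curve made of consecutive $i$-fronts. Cover it by at most $2/\delta$ trapezoids as in Step~1. In each of them, consider the total weight of the fronts of families $>i$ to the left of $\gamma$ and of families $<i$ to its right.

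This quantity starts below $CW$. It increases only at interactions, by at most $C\kappa W^2\le CW$ in all. It loses the weight of each front of another family that crosses $\gamma$ or is incoming at an interaction on $\gamma$. Outgoing fronts are controlled by \eqref{inter}. Adding over the trapezoids, the fronts met by $\gamma$ have total weight at most $CW/\delta\le CV$.

Now Lemma~\ref{path}-(i) gives (iv). Every state is the starting state of an $i$-path, so
\[
|w_i|\le\delta+C\kappa\delta^2+C\kappa V\delta\le2\delta
\]
if $c_*$ is small. This proves (i).

Finally, a rarefaction front is created with size at most $\nu$. Merging with a shock of its own family decreases its size. Meeting a front of another family, of size $\sigma''$, multiplies its size by $1+O(\kappa|\sigma''|)$. Hence its size never exceeds $\nu e^{C\kappa V}\le2\nu$.
\end{proof}

By (v), every $i$-path satisfies $\dot\gamma=\lambda_i(w)+O(\nu)$. Also, every front satisfies
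\begin{equation}\label{RH}
|\Delta_\alpha F-\dot x_\alpha\Delta_\alpha u|\le C\nu s_\alpha,\qquad
\Delta_\alpha q-\dot x_\alpha\Delta_\alpha\eta\le C_\eta\,\nu s_\alpha
\end{equation}
for each convex entropy pair, with $C_\eta$ independent of $\nu$. Here we use that exact weak shocks of a genuinely nonlinear family dissipate every convex entropy~\cite{Lax71}.

\subsection{Decay of the variation and of the amplitude}

\begin{proposition}\label{window}
Decrease $c_*$ if necessary, and let $\kappa V^2\le c_*$. Let $\bar w$ be a periodic datum satisfying \eqref{data}, and let $\bar u$ be the same datum in the original coordinates. Then there is a periodic entropy weak solution on $[0,1]\times\R$, continuous in time with values in $\Lo_{loc}$, such that
\begin{equation}\label{during}
\|w(t)\|_{\Li}\le2\delta,\qquad\TV(w(t);J)\le CV\delta\qquad(0\le t\le1,\ |J|\le\delta).
\end{equation}
At the final time,
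\begin{align}
\TV(w(1);J)&\le14\,n\,\delta\qquad(|J|\le\delta),\label{endTV}\\
\|w(1)\|_{\Li}^2&\le2\sup_{|J|\le2b\delta}\Big|\int_J\bar u\,dx\Big|+C\kappa V\delta^2 .\label{endamp}
\end{align}
The support of the solution spreads with speed at most $\Lambda+1$.
\end{proposition}

\begin{proof}
{\bf 1.} \emph{Existence.} Sample $\bar w$ on periodic grids whose mesh tends to zero. The resulting data satisfy \eqref{data} with $3V$ in place of $V$. Apply Proposition~\ref{apriori} and let $N\to\infty$. The approximations have locally bounded variation and are Lipschitz in time with values in $\Lo_{loc}$, uniformly in $N$. By Helly's theorem, a subsequence converges in $\Lo_{loc}$ at every time, and also a.e.\ at time $1$. By \eqref{RH} the limit is an entropy weak solution. It satisfies \eqref{during} and the statement on supports.

In the next two steps we work with the approximations. The points chosen at time $1$ are points of convergence that lie on no front of any approximation in the subsequence. Almost every point has these properties.

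\medskip\noindent{\bf 2.} \emph{Proof of \eqref{endTV}.} Fix $i\le n$ and points $x_1^-<x_1^+<\dots<x_H^-<x_H^+$ in an open interval $I$ of length $2\delta$. The $i$-paths $\gamma_h^\pm$ from $(1,x_h^\pm)$ all lie in one $i$-band. Let $m_h(t)$ be as in Lemma~\ref{path}, and let $\Sigma_h(t)$ be the total weight of all the fronts between $\gamma_h^-$ and $\gamma_h^+$. By Proposition~\ref{apriori}-(ii),(iii) and Lemma~\ref{path}-(ii),
\begin{equation}\label{mh}
\sum_h\Sigma_h(t)\le CV\delta,\qquad\sum_h|m_h(t)-m_h(1)|\le C\kappa V^2\delta .
\end{equation}
We measure the distance between paths with the density
\[
\phi(w):=1-\sum_{k\ne i}\frac{c_{iik}\,w_k}{\lambda_i^0-\lambda_k^0}\in\big[\tfrac12,2\big],
\qquad z_h(t):=\int_{\gamma_h^-(t)}^{\gamma_h^+(t)}\phi\,dx .
\]
Across a front one has
\[
\rho_\alpha:=\Delta_\alpha(\phi\lambda_i)-\dot x_\alpha\Delta_\alpha\phi
=\phi(w^+)\,\Delta_\alpha\lambda_i+\big(\lambda_i(w^-)-\dot x_\alpha\big)\Delta_\alpha\phi .
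\]
We evaluate this with Lemma~\ref{coord}, recalling that $\delta\le\kappa$.
\begin{itemize}
\item For a physical front of family $k\ne i$, the two terms equal $c_{iik}\sigma_\alpha$ and $-c_{iik}\sigma_\alpha$, up to $O(\kappa|\sigma_\alpha|)$.
\item For an $i$-front, $\rho_\alpha=\sigma_\alpha+O(\kappa|\sigma_\alpha|)$.
\item For a nonphysical front, $\rho_\alpha=O(\nu s_\alpha)$.
\end{itemize}
Hence \eqref{green}, applied to the pair of functions $\phi$ and $\phi\lambda_i$, gives
\[
\dot z_h=m_h+O(\kappa\Sigma_h)+O(\nu).
\]
Integrate over $[0,1]$ and sum over $h$. Since $z_h(0)\ge0$ and $\sum_hz_h(1)\le4\delta$, the bounds \eqref{mh} yield
\[
\sum_hm_h(1)\le4\delta+C\kappa V^2\delta+CH\nu .
\]
By \eqref{jump}, $w_i(1,x_h^+)-w_i(1,x_h^-)=m_h(1)+O(\kappa\delta\,\Sigma_h(1))$. Let $N\to\infty$ with the points fixed, and then take the supremum over the points. For small $c_*$, the limit $w_i(1,\cdot)$ has positive variation at most $5\delta$ on $I$. Its oscillation is at most $4\delta$, so its total variation on $I$ is at most $14\,\delta$. Summing over $i$ proves \eqref{endTV}.

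\medskip\noindent{\bf 3.} \emph{Proof of \eqref{endamp}.} Fix $i\le n$ and $\bar x$, and set $A:=w_i(1,\bar x)$. Let $\gamma$ be the $i$-path from $(1,\bar x)$. Let $\zeta$ be a backward solution, in the sense of Filippov~\cite{Fi}, of
\[
\dot\zeta=a_i(w(t,\zeta)),\qquad\zeta(1)=\bar x,
\]
and select the right trace on it. Thus, for a.e.\ $t$, $\dot\zeta$ lies between the two traces of $a_i$. At almost every time when $\zeta$ lies on a front, it has the speed of that front, which must therefore belong to family $i$. Across an $i$-front, $a_i$ jumps by $O(\kappa\delta^2)$. Consequently
\begin{equation}\label{speeds}
\dot\gamma=a_i+w_i+O(\kappa\delta),\qquad\dot\zeta=a_i+O(\kappa\delta)\qquad\text{for a.e. }t .
\end{equation}
Both curves lie in one $i$-band, and $|\gamma(0)-\zeta(0)|\le2b\delta$. At each time, the fronts between them have weight at most $CV\delta$.

We first compare the other components along the two curves. Let $k\ne i$, and apply \eqref{green} with $f=w_k^2$ and $h=\lambda_k^0w_k^2$. Each front contributes $(\lambda_k^0-\dot x_\alpha)\Delta_\alpha(w_k^2)$, which is $O(\delta^2s_\alpha)$. For $k$-fronts this holds because $\lambda_k^0-\dot x_\alpha=O(\delta)$, and for the others by \eqref{jump}. On either curve the boundary term is $(\lambda_i^0-\lambda_k^0)w_k^2+O(\delta^3)$. The integral of $f$ between the curves vanishes at $t=1$ and is $O(\delta^3)$ at $t=0$. Integrating in time, dividing by $\lambda_i^0-\lambda_k^0$, and combining the values of $k$, we find
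\begin{equation}\label{pi}
\int_0^1p_i\big|_\gamma\,dt-\int_0^1p_i\big|_\zeta\,dt=O(V\delta^3).
\end{equation}

Next apply \eqref{green} with $f=u_i$ and $h=F_i$. By \eqref{flux} and \eqref{speeds}, the boundary terms are
\[
(u_i\dot\gamma-F_i)\big|_\gamma=\tfrac12w_i^2-p_i+O(\kappa\delta^2),\qquad
(u_i\dot\zeta-F_i)\big|_\zeta=-\tfrac12w_i^2-p_i+O(\kappa\delta^2).
\]
By \eqref{RH}, the fronts contribute $O(\nu V\delta)=O(\kappa V\delta^2)$. Integrating in time and using \eqref{pi}, we obtain
\[
\frac12\int_0^1w_i^2\big|_\gamma\,dt+\frac12\int_0^1w_i^2\big|_\zeta\,dt
=-\int_{\zeta(0)}^{\gamma(0)}u_i(0,x)\,dx+O(\kappa V\delta^2).
\]
By Proposition~\ref{apriori}-(i),(iv), we have $w_i^2=A^2+O(\kappa V\delta^2)$ along $\gamma$. The second integral on the left is nonnegative. Therefore
\[
A^2\le2\sup_{|J|\le2b\delta}\Big|\int_Ju_i(0,x)\,dx\Big|+C\kappa V\delta^2 .
\]
The approximate data converge to $\bar u$ in $\Lo$ over a period, so \eqref{endamp} follows as $N\to\infty$.
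\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{main}}

We may assume $M>0$. Put $\delta:=16\,bM$ and $M_0:=\delta_*/(16\,b)$. Let $\theta\le1/2$ be the reciprocal of an integer, to be chosen in terms of $n$ and $\Lambda$, and set $V:=14\,n/\theta$.

\medskip\noindent{\bf 1.} Suppose first that $u_0$ is periodic and piecewise constant, with $|u_0|\le M$. Choose $T_0>0$ so small that a closed interval of length $\delta\theta T_0$ contains at most one jump of $u_0$. Define
\[
T_m:=\theta^{-m}T_0,\qquad t_0:=0,\qquad t_{m+1}:=t_m+T_m .
\]
Then $t_m\le2\theta T_m$ and $t_{m+1}\le2T_m$. We construct by induction a solution on $[0,t_m]$ with $|w|\le2\delta$ and
\begin{equation}\label{ind}
\|w(t_m)\|_{\Li}\le\delta,\qquad\TV(w(t_m);J)\le14\,n\,\delta\quad\text{whenever }|J|\le\delta\theta T_m .
\end{equation}
This holds for $m=0$. Assume it for some $m$. The equation is invariant under the change of variables $(t,x)\mapsto((t-t_m)/T_m,\,x/T_m)$, after which $w(t_m)$ satisfies \eqref{data}. If $\kappa V^2\le c_*$, Proposition~\ref{window} extends the solution up to $t_{m+1}$, with $|w|\le2\delta$. Since $T_m=\theta T_{m+1}$, the bound \eqref{endTV} is the second half of \eqref{ind} at step $m+1$.

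For the first half we return to the initial datum. On $[0,t_m]$ we have $|F_i(u)-\lambda_i^0u_i|\le C\delta^2$. Integrating the $i$-th equation over a parallelogram with sides of speed $\lambda_i^0$ gives
\[
\Big|\int_Ju_i(t_m,x)\,dx\Big|\le M|J|+C\delta^2t_m
\]
for every interval $J$. We use this for $|J|\le2b\delta T_m$, divide by $T_m$, and insert the result in \eqref{endamp}:
\[
\|w(t_{m+1})\|^2_{\Li}\le4bM\delta+C_2\theta\delta^2+C_2\kappa V\delta^2
=\Big(\frac14+C_2\theta+C_2\kappa V\Big)\delta^2,
\]
where $C_2=C_2(n,\Lambda)$.

We now fix the constants. First choose $\theta$ with $C_2\theta\le1/4$, which determines $V$. Then choose $\kappa$ with $\kappa V^2\le c_*$ and $C_2\kappa V\le1/4$. Both depend only on $n$ and $\Lambda$. Finally choose $\delta_*$, depending on $F$. With these choices \eqref{ind} holds at step $m+1$, and the solution is global.

Let $t_m<t\le t_{m+1}$, so that $t\le2T_m$. Cutting an interval $J$ into pieces of length $\delta T_m$ and using \eqref{during}, we find
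\[
\TV(w(t);J)\le CV\delta\Big(\frac{|J|}{\delta T_m}+1\Big)\le CV\Big(\frac{2|J|}{t}+\delta\Big).
\]
This proves \eqref{est}, with a constant $C_0$ that depends only on $n$ and $\Lambda$.

\medskip\noindent{\bf 2.} Now let $u_0$ be any datum with $\|u_0\|_{\Li}=M$. Approximate it in $\Lo_{loc}$ by periodic, piecewise constant data bounded by $M$. To do so, average $u_0$ on finer and finer grids, and extend periodically from larger and larger intervals. If $u_0$ is periodic, keep its period.

The corresponding solutions satisfy \eqref{est}. By the equation, they are therefore Lipschitz in time with values in $\Lo_{loc}$, uniformly on compact subsets of $(0,\infty)$. A subsequence converges in $C((0,\infty);\Lo_{loc})$. By bounded convergence, the weak formulation and the entropy inequalities pass to the limit, together with their initial terms. So do \eqref{est}, periodicity, and the bound (i) on the support.

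If $u_0$ has period $P$, apply \eqref{est} to an interval of $k$ periods, divide by $k$, and let $k\to\infty$. The variation of $u(t)$ over one period is at most $C_0P/t$. Since the mean is conserved, (ii) follows. \qed

\subsection{Conclusion of the proof of Theorem~\ref{entropy}-(i)}

By Theorem~\ref{main}, all elements of $S_T(\mathcal C_{[L,M]})$ are supported in one interval of length $\ell\le C(L+T)$. Their total variation is at most $\mathcal V:=C(L+T)/T$. On that interval, each component is the difference of two nondecreasing functions with values in $[0,\mathcal V]$.

We count these as in~\cite{DLG}. Divide both the interval and $[0,\mathcal V]$ into $k$ equal parts. Each nondecreasing function is within $2\ell\mathcal V/k$, in $\Lo$, of a monotone staircase on this grid. There are at most $\binom{2k}{k}\le4^k$ such staircases. With $k=\lceil4n\ell\mathcal V/\varepsilon\rceil$, we obtain a cover of $S_T(\mathcal C_{[L,M]})$ by at most $4^{2nk}$ balls of radius $\varepsilon$. Thus the entropy is at most $4nk$, which is at most $C(L+T)^2/(T\varepsilon)$ for small $\varepsilon$. \qed

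\section{Lower estimates}\label{sec4}

We follow the method of~\cite{AGN1,AGN2,ACN}, which combines a controllability statement with a counting argument.

\subsection{Controllability by simple waves}

Let $R(\beta)$ be the integral curve of $r_1$ through the origin, parametrized so that $\lambda_1(R(\beta))=\lambda_1^0+\beta$. Then $R'(0)=e_1$.

\begin{lemma}\label{control}
Assume that the system has an entropy with positive definite Hessian. Let $\psi$ be supported in $[-L,L]$, with $|\psi'|\le1/(2T)$ and with $\|\psi\|_{\Li}$ sufficiently small. Then $R(\psi(\cdot-\lambda_1^0T))\in S_T(\mathcal C_{[L,M]})$.
\end{lemma}

\begin{proof}
For $0\le t\le T$, the map $y\mapsto y-(T-t)\psi(y)$ has derivative between $1/2$ and $3/2$, and it fixes the points outside $[-L,L]$. Hence the formula
\[
u\big(t,\ y+\lambda_1^0t-(T-t)\psi(y)\big):=R(\psi(y))
\]
defines a Lipschitz solution of \eqref{CL} on $[0,T]\times\R$, with datum in $\mathcal C_{[L,M]}$. In the presence of an entropy with positive definite Hessian, a Lipschitz solution coincides with every bounded entropy weak solution that has the same datum~\cite[Chapter V]{D}. Therefore $u(T)=S_Tu(0)$.
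\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{entropy}-(ii)}

Let $k:=\lfloor L^2/(32\,T\varepsilon)\rfloor$, and divide $[-L,L]$ into $k$ equal intervals. On the $h$-th interval let $\psi_h$ be the tent function with slopes $\pm1/(2T)$. Its height is $L/(2kT)$ and its integral is $L^2/(2k^2T)$. For small $\varepsilon$, Lemma~\ref{control} applies to all the $2^k$ functions $\sum_h\xi_h\psi_h$ with $\xi\in\{0,1\}^k$.

Near the origin, $|R(\beta)-R(\beta')|\ge|\beta-\beta'|/2$. So if $\xi$ and $\xi'$ differ in $d$ places, the corresponding states are at distance at least $dL^2/(4k^2T)$ in $\Lo$. If this distance is at most $2\varepsilon$, then $d\le k/4$. By Hoeffding's inequality~\cite{H}, at most $2^ke^{-k/8}$ sequences differ from a given one in at most $k/4$ places. Every cover by sets of diameter at most $2\varepsilon$ therefore has at least $e^{k/8}$ elements. Since $k\ge L^2/(64\,T\varepsilon)$ for small $\varepsilon$, the estimate follows. \qed

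\end{document}
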